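\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{tikz-cd}
\usepackage{hyperref}
\usepackage[capitalize,noabbrev]{cleveref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{exmpl}[defn]{Example}
\newtheorem*{thm*}{Theorem}
\newtheorem{introthm}{Theorem}

\crefname{lem}{Lemma}{Lemmas}
\crefname{defn}{Definition}{Definitions}
\crefname{cor}{Corollary}{Corollaries}
\crefname{prop}{Proposition}{Propositions}
\crefname{thm}{Theorem}{Theorems}
\crefname{exmpl}{Example}{Examples}
\crefname{introthm}{Theorem}{Theorems}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
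\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nis}{\mathcal{N}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Let}{L_{\et}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\veff}{\mathrm{veff}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CHW}{\widetilde{\mathrm{CH}}{}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\cd}{\operatorname{cd}}

\title{Vector bundles of corank two and\\ arithmetic fracture squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
    We prove that a vector bundle of rank $d-2$ on a smooth affine variety of dimension $d$
    over an algebraically closed field of characteristic zero
    splits off a trivial line bundle if and only if its Chow--Witt Euler class vanishes.
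    The proof uses arithmetic fracture squares to show that
    motivic spaces of large weight satisfy \'etale descent.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Let $X$ be a smooth affine variety of dimension $d$ over a field $k$,
and let $V$ be a vector bundle of rank $r \ge 1$ on $X$.
We say that $V$ \emph{splits} if $V \cong V' \oplus \mathcal O_X$ for some bundle $V'$,
and we call $d-r$ the \emph{corank} of $V$.
By a theorem of Serre, bundles of negative corank always split.

Murthy treated corank zero in \cite{Mur}, and conjectured that the answer in corank one is the same.
This was confirmed by Asok--Fasel for $d = 3, 4$ in \cite{AF14,AF15},
and by Asok--Bachmann--Hopkins for all $d$ in \cite{ABH}:
\begin{thm*}[Murthy, Asok--Fasel, Asok--Bachmann--Hopkins]
    Suppose that $k$ is algebraically closed of characteristic zero and that $r \ge d-1$.
    Then $V$ splits if and only if $c_r(V) = 0$ in $\CH^r(X)$.
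\end{thm*}

In this paper we solve the splitting problem in corank two.
Here the top Chern class is too coarse, by examples of Mohan Kumar \cite{MK}.
It is refined by the Euler class $e(V) \in \CHW^r(X, \det V^\vee)$,
which is the first obstruction to splitting, and the only one if $r = d$ \cite[Chapter 8]{Mor}.
In corank two it is followed by two more obstructions, in cohomological degrees $d-1$ and $d$,
with coefficients in higher homotopy sheaves of $\A^{d-2} \setminus 0$.
These were recently studied by Liu--Yang \cite{LY}.
They show that $e(V)$ decides the problem if certain cohomology groups of $X$ vanish,
or if in addition to a weaker vanishing hypothesis certain Steenrod operations are surjective.
They obtain an unconditional result when $X$ is the total space of a vector bundle of rank at least two.
We show that over an algebraically closed field of characteristic zero no hypothesis on $X$ is needed.

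Our results depend on $X$ through a single number.
Write $\delta(X)$ for the smallest integer that bounds the cohomological dimension (for torsion coefficients)
of the \'etale site of $X$ and of all residue fields of $X$.
We have $\delta(X) \le d + \cd(k)$, and $\delta(X) \le d$ if $X$ is a real variety without real points,
see \cref{section:examples}.

\begin{introthm}[\cref{thm:euler}] \label{intro:euler}
    Let $X$ be a smooth affine variety over a field $k$ of characteristic zero,
    and let $V$ be a vector bundle of rank $r \ge \delta(X) - 2$ on $X$.
    Then $V$ splits if and only if $e(V) = 0$.

    In particular, this holds in corank two if $k$ is algebraically closed,
    or if $k = \mathbb R$ and $X(\mathbb R) = \emptyset$,
    and it holds in corank one if $\cd(k) \le 1$.
\end{introthm}

The bound cannot be improved: over $\mathbb C$ there is a bundle of corank three
with vanishing Euler class that does not split (\cref{prop:sharp}).
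\cref{intro:euler} is the first case of a result in higher corank.
Here $\one$ is the motivic sphere spectrum, and $\tau_{\le s}$ is truncation in the homotopy t-structure.

\begin{introthm}[\cref{thm:main}] \label{intro:general}
    Let $X$ be a smooth affine variety over a field of characteristic zero,
    and let $V$ be a vector bundle of rank $r \ge 2$ with $2r \ge \delta(X)$.
    Put $s = \max(0, \delta(X) - r - 2)$.
    Then $V$ splits if and only if its Euler class in the cohomology theory $\tau_{\le s} \one$ vanishes.
\end{introthm}

Both theorems come from a descent statement for the weakly cellular classes $O(S^{p,q})$ of \cite{ABH},
whose definition is recalled in \cref{section:unstable}.

\begin{introthm}[\cref{thm:unstable}] \label{intro:descent}
    Let $k$ be a field of characteristic zero, let $q \ge 2$, and let $\Phi \in O(S^{q+2,q})$.
    Let $X$ be a smooth $k$-scheme whose residue fields have cohomological dimension at most $q$.
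    Then $\Phi$ satisfies \'etale hyperdescent on \'etale $X$-schemes.
\end{introthm}

We follow the method by which Mattis constructs fracture squares in $\infty$-topoi \cite{Mat}.
One first treats sheaves of spectra, which are glued from their rationalization and their $\ell$-completions.
One then climbs a tower whose layers are infinite loop objects,
and passes to the limit using a bound on the dimension of the topos.
We apply this scheme to the property of satisfying \'etale descent.
To deduce \cref{intro:euler}, we compare $\A^r \setminus 0$ with the first two slices of its suspension spectrum.
The fiber of the comparison map has weight at least $r+2$, so it satisfies \'etale descent on $X$.
Its \'etale stalks are rationally trivial and have highly connected $\ell$-completions,
so a second fracture square shows that they are highly connected.
All obstructions that come from this fiber then lie above the cohomological dimension of $X$.
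In particular, we never compute a higher homotopy sheaf of $\A^r \setminus 0$.

Several other ingredients are borrowed.
For motivic cohomology, \'etale descent in large weight is due to Suslin \cite{Sus}.
The passage from motives to motivic spectra by means of Levine's convergence theorem \cite{Lev13}
is modeled on \cite{BEO} and \cite{ABH}.
The passage from spectra to spaces rests on the $\mathbb P^1$-Freudenthal theorem of \cite{ABH}.
We work in characteristic zero because we use that theorem in its integral form,
as well as resolution of singularities.
For comparison theorems on cellular varieties see \cite{ABH26},
and for real varieties in coranks zero and one see \cite{AFL}.

\subsection*{Notation}
From now on $k$ is a field of characteristic zero, and $\ell$ is a prime number.
Smooth and \'etale schemes are separated and of finite type.
A sheaf is \emph{$n$-connective} if its homotopy sheaves vanish in degrees less than $n$,
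and a map is $n$-connective if its fibers are.
\begin{center}
    \begin{tabular}{ l|l }
        $\Spc(k)$, $\SH(k)$ & motivic spaces and motivic spectra over $k$ \\
        $\DM^{\eff}(k)$ & effective motives over $k$ \\
        $S^{p,q}$ & the motivic sphere $S^{p-q} \wedge \mathbb G_m^{\wedge q}$ \\
        $f_q$, $s_q$ & the $q$-effective cover and the $q$-th slice \\
        $\Nis_X$ & the $\infty$-topos of Nisnevich sheaves on \'etale $X$-schemes \\
        $\Phi_X$ & the restriction of a motivic space or spectrum $\Phi$ to $\Nis_X$ \\
        $L_\Q$, $L_\ell$ & rationalization and $\ell$-completion \\
        $E/\ell$ & the cofiber of multiplication by $\ell$ on $E$
    \end{tabular}
\end{center}

\newpage

\section{\'Etale Local Sheaves}
\label{section:local}
Until the end of \cref{section:spheres}, we fix a smooth $k$-scheme $X$ of dimension $d$
and an integer $\delta \ge 0$ such that every residue field of $X$ has cohomological dimension at most $\delta$.
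The same bound then holds for all \'etale $X$-schemes. We put $b = d + \delta + 1$.
This section contains the formal part of the argument, including both uses of fracture squares.

The $\infty$-topos $\Nis_X$ is locally of homotopy dimension $\le d$ \cite[Theorem 3.18]{CM}, and hence hypercomplete.
Write $\Let \colon \Nis_X \to \Nis_X$ for \'etale hypersheafification.
It is left exact and commutes with restriction to \'etale $X$-schemes.
We use the same symbol for sheaves of spectra.

\begin{defn}
    A sheaf $F$ of anima or spectra in $\Nis_X$ is \emph{\'etale local} if $F \to \Let F$ is an equivalence.
    Its \emph{\'etale stalks} are its values on the strict henselizations of $X$.
\end{defn}

\begin{lem} \label{lem:dimension}
    The following statements hold.
    \begin{enumerate}
        \item An \'etale local sheaf is the limit of its \'etale Postnikov tower.
        \item Let $F$ be an $n$-connective sheaf of spectra, or an $n$-connective pointed sheaf of anima with $n \ge b+2$.
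            Then $\Let F$ is $(n-b)$-connective in $\Nis_X$.
        \item \'Etale local sheaves of spectra are closed under limits and colimits.
    \end{enumerate}
\end{lem}
\begin{proof}
    Let $U$ be \'etale over $X$, let $M$ be an abelian \'etale sheaf on $U$,
    and let $\varepsilon$ be the map from the \'etale to the Nisnevich site.
    The stalks of $R^i \varepsilon_* M$ are Galois cohomology groups of fields of cohomological dimension at most $\delta$.
    They vanish for $i > \delta + 1$ \cite[I.3.2]{Ser}.
    By the Leray spectral sequence, $H^i_{\et}(U, M) = 0$ for $i > b$.
    Such a uniform bound implies (1), see \cite[Section 2]{CM},
    and (2) follows by induction along the Postnikov tower.

    Closure under limits and finite colimits is clear.
    By (2), the $i$-th homotopy group of the sections of an \'etale hypersheaf of spectra
    depends only on its truncation to the degrees $[i, i+b]$.
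    Since \'etale cohomology commutes with direct sums, so does the functor of sections over $U$.
    This gives (3).
\end{proof}

\begin{lem} \label{lem:fracture}
    Let $F$ be a sheaf of spectra in $\Nis_X$.
    If $L_\Q F$ and all $F/\ell$ are \'etale local, then so is $F$.
\end{lem}
\begin{proof}
    By \cite[Corollary 7.3]{Mat} there is a cartesian square
    \begin{center}
        \begin{tikzcd}
            F \arrow[r] \arrow[d] & \prod_\ell L_\ell F \arrow[d] \\
            L_\Q F \arrow[r] & L_\Q \prod_\ell L_\ell F.
        \end{tikzcd}
    \end{center}
    The upper right corner is built from the sheaves $F/\ell$ by extensions and limits.
    The lower right corner is a sequential colimit of copies of the upper right one.
    By \cref{lem:dimension}, both are \'etale local, and hence so is the pullback.
\end{proof}

For sheaves of anima we need an approximate notion, which also records the $\ell$-adic connectivity of the stalks.

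\begin{defn}
    Let $N \ge 1$ and $n \ge 0$. Write $\Good(N,n)$ for the class of pointed connected sheaves $F \in \Nis_X$ such that
    \begin{enumerate}
        \item[(a)] the map $F \to \Let F$ is $N$-connective, and
        \item[(b)] every \'etale stalk $Z$ of $F$ satisfies $\widetilde H_i(Z; \F_\ell) = 0$ for all $i < n$ and all $\ell$.
    \end{enumerate}
    We call $F$ \emph{$n$-good} if it lies in $\Good(N,n)$ for all $N$.
\end{defn}
As $\Nis_X$ is hypercomplete, condition (a) holds for all $N$ exactly if $F$ is \'etale local.
For a connected nilpotent anima $Z$, the vanishing in (b) is equivalent to $L_\ell Z$ being $n$-connective \cite[Chapters I and VI]{BK}.

\begin{lem} \label{lem:good}
    Let $N \ge 1$ and $n \ge 1$.
    \begin{enumerate}
        \item If $F' \to F \to F''$ is a fiber sequence with $F', F'' \in \Good(N,n)$, then $F \in \Good(N,n)$.
        \item Every $\max(n, N+b+2)$-connective pointed sheaf lies in $\Good(N,n)$.
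        \item Let $E$ be a $1$-connective \'etale local sheaf of spectra such that the \'etale stalks of $E/\ell$ are $n$-connective for all $\ell$.
            Then $\Omega^\infty E$ is $n$-good.
        \item If $F$ is simply connected and $n$-good, then $\Omega F$ is $(n-1)$-good.
    \end{enumerate}
\end{lem}
\begin{proof}
    In (1), the sheaf $F$ is connected, and (b) follows from the Serre spectral sequence.
    For (a), consider the factorization
    \begin{equation*}
        F \to F'' \times_{\Let F''} \Let F \to \Let F.
    \end{equation*}
    The second map is a base change of $F'' \to \Let F''$, so it is $N$-connective.
    The first is a map over the connected sheaf $F''$.
    Since $\Let$ is left exact, its fiber over the base point is the map $F' \to \Let F'$.
    Hence it is $N$-connective as well.

    In (2), both $F$ and $\Let F$ are $(N+1)$-connective by \cref{lem:dimension}, which gives (a), and (b) is clear.
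    In (3) and (4), the sheaves are \'etale local because $\Omega^\infty$ and $\Omega$ preserve limits.
    Condition (b) follows because $\ell$-completion commutes with $\Omega^\infty$ on $1$-connective spectra,
    and with $\Omega$ on simply connected anima.
\end{proof}

The next lemma is our only source of sections.

\begin{lem} \label{lem:sections}
    Suppose that $\delta \ge 2$, and that $H^i_{\et}(X, M) = 0$ for all torsion sheaves $M$ and all $i > \delta$.
    Let $F$ be a $(\delta+1)$-good sheaf whose \'etale stalks are nilpotent with torsion homotopy groups.
    If $F' \in \Nis_X$ is Nisnevich-locally equivalent to $F$ as an unpointed sheaf, then $F'(X) \neq \emptyset$.
\end{lem}
\begin{proof}
    Let $Z$ be an \'etale stalk of $F$.
    Then $L_\Q Z$ is contractible and every $L_\ell Z$ is $(\delta+1)$-connective.
    The unstable fracture square (\cite{BK}, or \cite[Theorem 8.7]{Mat} for the $\infty$-topos of anima) becomes a fiber sequence
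    \begin{equation*}
        Z \to \prod_\ell L_\ell Z \to L_\Q \prod_\ell L_\ell Z.
    \end{equation*}
    Thus $Z$ is $\delta$-connective.

    The map $F' \to \Let F'$ is Nisnevich-locally an equivalence, so $F'$ is \'etale local.
    As an \'etale hypersheaf, it is $\delta$-connective with the same stalks as $F$.
    Its \'etale truncation $\tau_{\le \delta-1} F'$ is therefore terminal.
    For $i \ge \delta$, the obstruction to lifting a section of $\tau_{\le i-1} F'$ to $\tau_{\le i} F'$
    lies in $H^{i+1}_{\et}(X, M_i)$, where $M_i$ is an abelian sheaf whose stalks are the groups $\pi_i(Z)$.
    This group vanishes by assumption.
    We obtain a compatible family of sections of the Postnikov tower,
    and hence a section of $F'$ by \cref{lem:dimension}.
\end{proof}

\section{Stable \'Etale Descent}
\label{section:stable}
We now prove \'etale descent for motivic spectra of weight at least $\delta$, starting with motives.
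We identify motives with $H\Z$-modules \cite{RO}.

\begin{lem} \label{lem:motives}
    Let $M \in \DM^{\eff}(k)$ and $q \ge \delta$. Then $M(q)_X$ is \'etale local.
    If $M$ is connective, then the \'etale stalks of $M(q)_X/\ell$ are connective.
\end{lem}
\begin{proof}
    First let $W$ be a smooth $k$-scheme whose residue fields have cohomological dimension at most $n$.
    We claim that $\Z(n)_W$ is \'etale local.
    For $\Q(n)_W$ this follows from \cite[Proposition 14.23]{MVW}.
    The Beilinson--Lichtenbaum theorem \cite{Voe} states that $\Z/\ell(n)_W$ is obtained from $R\varepsilon_* \mu_\ell^{\otimes n}$
    by discarding the cohomology sheaves of degree greater than $n$.
    These sheaves vanish by the assumption on $W$. So the claim follows from \cref{lem:fracture}.

    By resolution of singularities, $\DM^{\eff}(k)$ is generated under shifts and colimits
    by the motives $M(Y)$ of connected smooth projective varieties.
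    By \cref{lem:dimension}, it is enough to prove the first statement for $M = M(Y)$. Put $e = \dim Y$.
    By Poincar\'e duality, $M(Y)(q)_X$ is the direct image of $\Z(q+e)[2e]_{X \times Y}$ along the projection to $X$.
    The residue fields of $X \times Y$ have cohomological dimension at most $\delta + e \le q + e$ \cite[II.4.2]{Ser}.
    Hence the claim applies, and the direct image is \'etale local.

    For the second statement, let $\mathcal O$ be a strict henselization of $X$.
    It contains an algebraic closure $\bar k$ of $k$.
    A primitive $\ell$-th root of unity gives a class $\tau \in H^0(\bar k, \Z/\ell(1))$, and we get natural maps
    \begin{equation*}
        \Gamma(\bar k, M/\ell) \xrightarrow{\tau^q} \Gamma(\bar k, M(q)/\ell) \to \Gamma(\mathcal O, M(q)/\ell).
    \end{equation*}
    For $M = M(Y)$ as above, the claim identifies the three terms, up to the shift $[2e]$, with the \'etale cohomology complexes
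    \begin{equation*}
        R\Gamma(Y_{\bar k}, \mu_\ell^{\otimes e}), \quad
        R\Gamma(Y_{\bar k}, \mu_\ell^{\otimes (q+e)}), \quad
        R\Gamma(Y_{\mathcal O}, \mu_\ell^{\otimes (q+e)}).
    \end{equation*}
    So the first map is an equivalence, and the second is one by proper base change.
    All three terms preserve colimits in $M$. Thus both maps are equivalences for every effective motive.
    If $M$ is connective, then so is the first term.
\end{proof}

Let $\SH(k)^{\veff}$ be the category of very effective spectra.
It is generated under colimits and extensions by the $\Sigma^\infty Y_+$ with $Y$ smooth, and it is closed under tensor products.
Its objects are connective, and if $E$ is connective then $f_q E \in \Sigma^{q,q}\SH(k)^{\veff}$ \cite[Proposition 4]{Bac}.
The cofiber of $f_1 \one \to \one$ is $H\Z$ \cite{Lev08}.
For $E \in \Sigma^{q,q}\SH(k)^{\veff}$ and $j \ge 0$, put
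\begin{equation*}
    E_j = (f_1 \one)^{\otimes j} \otimes E \in \Sigma^{q+j,q+j}\SH(k)^{\veff}.
\end{equation*}
These spectra form a tower over $E_0 = E$, with cofiber sequences
\begin{equation} \label{eq:tower}
    E_{j+1} \to E_j \to H\Z \otimes E_j \simeq M_j(q+j)[q+j],
\end{equation}
where $M_j$ is a connective effective motive.
To control this tower we use a special case of \cite[Theorem 4]{Lev13}.

\begin{thm*}[Levine]
    Let $K$ be a field of characteristic zero and finite cohomological dimension,
    let $E \in \SH(K)$ be compact, and let $i \in \Z$.
    Then the map $\pi_i \Gamma(K, f_n E) \to \pi_i \Gamma(K, E)$ is zero for all large $n$.
\end{thm*}

\begin{lem} \label{lem:connectivity}
    Let $K$ be a field of characteristic zero with $\cd(K) \le \delta$,
    and let $E \in \Sigma^{q,q}\SH(K)^{\veff}$ with $q \ge \delta$.
    Then $\Gamma(K, E/\ell)$ is $(q-\delta)$-connective.
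\end{lem}
\begin{proof}
    The conclusion is stable under colimits and extensions, so we may assume that $E = \Sigma^{q,q}\Sigma^\infty Y_+$.
    We apply \cref{lem:motives} to $\operatorname{Spec} K$, with $K$ as the base field.
    It shows that $\Gamma(K, H\Z \otimes E_j/\ell)$ is the Galois hypercohomology of a $(q+j)$-connective complex with torsion homotopy groups.
    Hence it is $(q+j-\delta)$-connective.
    By \eqref{eq:tower}, the map
    \begin{equation*}
        \pi_i \Gamma(K, E_j/\ell) \to \pi_i \Gamma(K, E/\ell)
    \end{equation*}
    is therefore surjective for all $j$ and all $i < q - \delta$.
    On the other hand, $E_j/\ell \to E/\ell$ factors through $f_{q+j}(E/\ell)$, and $E/\ell$ is compact.
    So the map is zero for large $j$ by Levine's theorem.
\end{proof}

\begin{prop} \label{prop:stable}
    Let $E \in \Sigma^{m+q,q}\SH(k)^{\veff}$ with $q \ge \delta$.
    Then $E_X$ is \'etale local, and the \'etale stalks of $E_X/\ell$ are $(m+q)$-connective.
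    In particular, if $m \ge 1$, then $(\Omega^\infty E)_X$ is $(m+q)$-good.
\end{prop}
\begin{proof}
    The last statement follows from the others by \cref{lem:good}~(3).
    For these we may shift and assume that $m = 0$.
    We check the hypotheses of \cref{lem:fracture}.
    Recall that the homotopy sheaves of a motivic spectrum are strictly $\A^1$-invariant.
    Thus their sections over a connected smooth scheme inject into their sections over its function field \cite{Mor}.

    We have $L_\Q E \simeq E^+ \oplus E^-$, where $E^+$ is a rational motive,
    and the homotopy sheaves of $E^-$ are modules over the rationalized Witt sheaf \cite[Section 16.2]{CD}.
    Rational motives satisfy \'etale hyperdescent \cite[Theorem 14.3.4]{CD}.
    The function field of a connected \'etale $X$-scheme has finite cohomological dimension,
    so it is not formally real and its Witt ring is torsion.
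    Hence $E^-_X = 0$, and $L_\Q E_X$ is \'etale local.

    Now fix $\ell$.
    Applying \cref{lem:connectivity} to the same function fields,
    we see that $(E_j/\ell)_X$ is $(q+j-\delta)$-connective.
    By \eqref{eq:tower} and \cref{lem:motives}, the cofiber of $(E_j/\ell)_X \to (E/\ell)_X$
    is \'etale local and has $q$-connective \'etale stalks.
    Taking $j = \delta$ proves the statement about stalks.
    Moreover, the two maps
    \begin{equation*}
        (E/\ell)_X \to \Let (E/\ell)_X \quad \text{and} \quad (E_j/\ell)_X \to \Let (E_j/\ell)_X
    \end{equation*}
    have the same fiber.
    By \cref{lem:dimension}, this fiber is $(q+j-\delta-b-1)$-connective.
    As $j$ is arbitrary, it vanishes.
\end{proof}

\section{Unstable \'Etale Descent}
\label{section:unstable}
In this section we pass from spectra to spaces.
For $p \ge q \ge 0$, let $O(S^{p,q})$ be the smallest class of pointed motivic spaces
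that contains $S^{p,q} \wedge Y_+$ for all smooth $Y$
and is closed under colimits and cofiber extensions \cite[Section 3]{ABH}.
Its members are $(p-q)$-connective. Directly from the definition we get:
\begin{itemize}
    \item $O(S^{p,q}) \subseteq O(S^{p',q'})$ if $p-q \ge p'-q'$ and $q \ge q'$,
    \item $\Sigma^{2,1}$ maps $O(S^{p,q})$ to $O(S^{p+2,q+1})$, and
    \item $\Sigma^\infty$ maps $O(S^{p,q})$ to $\Sigma^{p,q}\SH(k)^{\veff}$.
\end{itemize}
We will also use that $\Omega^{1,1}$ preserves $n$-connective spaces for $n \ge 1$ \cite[Theorem 6.13]{Mor},
so that $\Omega^{2,1}$ lowers connectivity by at most one.
The essential input is \cite[Theorem 1]{ABH}:

\begin{thm*}[Asok--Bachmann--Hopkins]
    Let $\Psi \in O(S^{p,q})$ with $p-q \ge 2$ and $q \ge 2$, and put $a = \min(2p-1, p+2q-1)$.
    Then the fiber of $\Psi \to \Omega^{2,1}\Sigma^{2,1}\Psi$ lies in $O(S^{a,2q})$.
\end{thm*}
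Note that
\begin{equation} \label{eq:gain}
    a - 2q = \min\bigl(2(p-q)-1,\ (p-q)+q-1\bigr) \ge (p-q)+1.
\end{equation}
For a pointed motivic space $\Psi$, write $G(\Psi)$ for the fiber of $\Psi \to \Omega^\infty\Sigma^\infty\Psi$.

\begin{lem} \label{lem:tower}
    Let $\Psi$, $p$, $q$ and $a$ be as in the theorem above.
    There are pointed motivic spaces $G_0 = G(\Psi), G_1, G_2, \dots$ and fiber sequences
    \begin{equation*}
        \Omega^{2i,i}\Psi_i \to G_i \to G_{i+1},
    \end{equation*}
    such that $\Psi_i \in O(S^{a+4i,2q+2i})$ and $G_i$ is $(a-2q+i)$-connective.
\end{lem}
\begin{proof}
    The space $\Omega^\infty\Sigma^\infty\Psi$ is the colimit of the sequence of spaces $\Omega^{2i,i}\Sigma^{2i,i}\Psi$.
    Let $G_i$ be the fiber of the map from the $i$-th term to the colimit,
    and let $\Psi_i$ be the fiber of $\Sigma^{2i,i}\Psi \to \Omega^{2,1}\Sigma^{2i+2,i+1}\Psi$.
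    This gives the fiber sequences.
    The theorem, applied to $\Sigma^{2i,i}\Psi \in O(S^{p+2i,q+i})$, shows that $\Psi_i \in O(S^{a+4i,2q+2i})$.
    So $\Omega^{2i,i}\Psi_i$ is $(a-2q+i)$-connective.
    Finally, $G_i$ is a filtered colimit of finite extensions of the spaces $\Omega^{2l,l}\Psi_l$ with $l \ge i$.
\end{proof}

The layers of this tower are loop spaces, so we allow these in the induction.

\begin{defn}
    A pointed motivic space has \emph{type $(m,q)$} if it is equivalent to $\Omega^{2j,j}\Psi$
    for some $j \ge 0$ and some $\Psi \in O(S^{m+q+2j,q+j})$.
\end{defn}
For $m \ge 1$, a space of type $(m,q)$ is $m$-connective.

\begin{thm} \label{thm:unstable}
    Let $\Phi$ be of type $(m,q)$ with $m \ge 2$ and $q \ge \max(2,\delta)$.
    Then $\Phi_X$ is $(m+q)$-good. In particular, it is \'etale local.
\end{thm}
\begin{proof}
    Fix $N \ge 1$ and put $n = m+q$.
    We show by descending induction on $m' \ge m$ that $\Phi_X \in \Good(N,n)$ for every $\Phi$ of type $(m',q)$.
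    For large $m'$ this is \cref{lem:good}~(2).

    For the inductive step, write $\Phi = \Omega^{2j,j}\Psi$ with $\Psi \in O(S^{p_0,q_0})$,
    where $p_0 = m'+q+2j$ and $q_0 = q+j$.
    Apply \cref{lem:tower} to $\Psi$, and then apply $\Omega^{2j,j}$. We get fiber sequences
    \begin{equation*}
        \Omega^{2(i+j),i+j}\Psi_i \to \Omega^{2j,j}G_i \to \Omega^{2j,j}G_{i+1},
    \end{equation*}
    with $\Psi_i \in O(S^{a+4i,2q_0+2i})$.
    By \eqref{eq:gain} we have $a - 2q_0 \ge m'+j+1$. Hence
    \begin{equation*}
        (a+4i) - (2q_0+2i) \ge (m'+1) + (i+j) \quad \text{and} \quad 2q_0+2i \ge q + (i+j).
    \end{equation*}
    So the left-hand terms have type $(m'+1,q)$, and their restrictions lie in $\Good(N,n)$ by induction.
    The space $\Omega^{2j,j}G_i$ is $(m'+1+i)$-connective, so its restriction lies in $\Good(N,n)$ for large $i$.
    Using \cref{lem:good}~(1) finitely many times, we find that $(\Omega^{2j,j}G_0)_X \in \Good(N,n)$.

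    It remains to consider the fiber sequence
    \begin{equation*}
        \Omega^{2j,j}G_0 \to \Phi \to \Omega^\infty \Sigma^{-2j,-j}\Sigma^\infty\Psi.
    \end{equation*}
    The spectrum $\Sigma^{-2j,-j}\Sigma^\infty\Psi$ lies in $\Sigma^{m'+q,q}\SH(k)^{\veff}$.
    By \cref{prop:stable}, the base restricts to an $n$-good sheaf.
    One more application of \cref{lem:good}~(1) completes the induction.
\end{proof}

\begin{cor} \label{cor:stabilization}
    Let $\Psi \in O(S^{p,q})$ with $p-q \ge 2$, $q \ge 2$ and $2q \ge \delta$.
    Then $G(\Psi)_X$ is $a$-good, where $a = \min(2p-1,p+2q-1)$.
\end{cor}
\begin{proof}
    The layers $\Omega^{2i,i}\Psi_i$ of \cref{lem:tower} have type $(a-2q,2q)$, and $a - 2q \ge 3$.
    By \cref{thm:unstable} they restrict to $a$-good sheaves.
    For each $N$, we have $(G_i)_X \in \Good(N,a)$ for large $i$ by \cref{lem:good}~(2),
    and hence for $i = 0$ by \cref{lem:good}~(1).
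\end{proof}

\section{Slice Truncations of Motivic Spheres}
\label{section:spheres}
We apply the previous section to the sphere $S^{2r-1,r} \simeq \A^r \setminus 0$.
Its weight $r$ may be smaller than $\delta$, so we first have to remove the part of small weight.

\begin{lem} \label{lem:sphere}
    If $r \ge 2$ and $2r \ge \delta$, then $G(S^{2r-1,r})_X$ is $(4r-3)$-good.
\end{lem}
\begin{proof}
    For $r \ge 3$ this is \cref{cor:stabilization}. Let $r = 2$, so that $\delta \le 4$.
    The space $H = S^{3,2} \simeq \mathrm{SL}_2$ is the loop space of $B\mathrm{SL}_2$ in $\Spc(k)$ \cite[Chapter 6]{Mor}.
    Colimits in $\Spc(k)$ are universal \cite[Proposition 3.15]{Hoy}.
    Therefore Ganea's argument identifies the fiber of the counit $\Sigma H \to B\mathrm{SL}_2$
    with the join $H * H \simeq S^{7,4}$.
    The induced map $\Omega\Sigma H \to H$ is a retraction of the unit $H \to \Omega\Sigma H$,
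    so the fiber of the unit is $\Omega^2 S^{7,4}$.
    We obtain a fiber sequence
    \begin{equation*}
        \Omega^2 S^{7,4} \to G(S^{3,2}) \to \Omega G(S^{4,2}).
    \end{equation*}
    Both $S^{7,4}$ and $G(S^{4,2})$ are $3$-connective.
    They restrict to $7$-good sheaves by \cref{thm:unstable,cor:stabilization}.
    By \cref{lem:good}~(4) and (1), the sheaf $G(S^{3,2})_X$ is $5$-good.
\end{proof}

For $t \ge 1$, let $A_t$ be the cofiber of $f_t \one \to \one$.
It is connective, and it is a finite extension of the slices $s_0 \one, \dots, s_{t-1} \one$.
We need the following part of the computation of these slices \cite{Lev14}, \cite[Theorem 2.12]{RSO}:
\begin{equation} \label{eq:slices}
    \parbox{0.82\textwidth}{We have $s_0 \one \simeq H\Z$ and $s_1 \one \simeq \Sigma^{1,1} H\Z/2$.
    For $j \ge 1$, the slice $s_j \one$ is a finite sum of spectra $\Sigma^{2j-u,j} H\Lambda$ with $u \ge 1$ and $\Lambda$ a finite abelian group.}
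\end{equation}
Write $\Phi_{r,t}$ for the fiber of the canonical map
\begin{equation} \label{eq:comparison}
    S^{2r-1,r} \to \Omega^\infty \Sigma^{2r-1,r} A_t.
\end{equation}

\begin{prop} \label{prop:fiber}
    Let $r \ge 2$ and $t \ge 1$, and suppose that $\delta \le \min(2r, r+t)$.
    Then $(\Phi_{r,t})_X$ is $(\delta+1)$-good, and its \'etale stalks are nilpotent with torsion homotopy groups.
\end{prop}
\begin{proof}
    There is a fiber sequence
    \begin{equation*}
        G(S^{2r-1,r}) \to \Phi_{r,t} \to \Omega^\infty \Sigma^{2r-1,r} f_t \one.
    \end{equation*}
    The spectrum on the right lies in $\Sigma^{m+q,q}\SH(k)^{\veff}$ for $m = r-1 \ge 1$ and $q = r+t \ge \delta$.
    So the base restricts to a $(\delta+1)$-good sheaf by \cref{prop:stable}.
    The same holds for the fiber by \cref{lem:sphere}, as $4r-3 \ge 2r+1 \ge \delta+1$.
    The first claim now follows from \cref{lem:good}~(1).

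    The stalks of $S^{2r-1,r}$ are simply connected if $r \ge 3$, and are connected loop spaces if $r = 2$.
    In both cases they are nilpotent.
    A connected fiber of a map out of a nilpotent anima is nilpotent,
    so the stalks of $\Phi_{r,t}$ are nilpotent.

    Finally, consider the maps
    \begin{equation*}
        S^{2r-1,r} \to \Omega^\infty \Sigma^{2r-1,r} A_t \to K(\Z(r), 2r-1).
    \end{equation*}
    The second induces isomorphisms on rationalized homotopy sheaves by \eqref{eq:slices}.
    Asok--Fasel--Hopkins prove that the composite does so over any field that is not formally real \cite[Section 5.3]{AFH}.
    This applies to the function field of every connected \'etale $X$-scheme.
    So the kernel and cokernel of the map induced by \eqref{eq:comparison} on each homotopy sheaf have torsion sections over these fields.
    These kernels and cokernels are strictly $\A^1$-invariant, so their stalks on $X$ are torsion as well.
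    The long exact sequence of homotopy groups gives the last claim.
\end{proof}

\section{Splitting Vector Bundles}
\label{section:splitting}
Let $\pi \colon X \to \operatorname{Spec} k$ be a smooth affine variety, and let $V$ be a vector bundle of rank $r \ge 1$ on $X$.
We now prove the splitting theorems.

Let $S^V = V/(V \setminus 0)$ be the Thom space of $V$, a pointed motivic space over $X$.
The zero section defines a map $z \colon S^0 \to S^V$.
For $B \in \SH(k)$ put
\begin{equation*}
    B^V(X) = [\one_X, \Sigma^\infty S^V \otimes \pi^* B]_{\SH(X)}.
\end{equation*}

\begin{defn}
    Suppose that $B$ comes with a map $u \colon \one \to B$.
    The \emph{Euler class} of $V$ in $B$ is $e_B(V) = z \otimes \pi^* u \in B^V(X)$.
\end{defn}
This class is natural in $B$.
If $V$ splits, then $z$ is null, and all Euler classes vanish.
For $B = H\Z = A_1$ we get $c_r(V) \in \CH^r(X)$.
For $B = \tau_{\le 0} \one$, the homotopy module $\KMW_*$,
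we get the Chow--Witt Euler class $e(V) \in \CHW^r(X, \det V^\vee)$ \cite{DJK,Lev20}.
The latter agrees with Morel's obstruction class up to a unit \cite{AF16}.

\begin{prop} \label{prop:lift}
    Let $r \ge 2$ and $t \ge 1$, and suppose that $\delta(X) \le \min(2r, r+t)$.
    If $e_{A_t}(V) = 0$, then $V$ splits.
\end{prop}
\begin{proof}
    Put $\delta = \min(2r, r+t) \ge 3$.
    Then \cref{prop:fiber,lem:sections} apply to $X$ and $\delta$.

    We work in $\Spc(X)$.
    Since $V$ is contractible there, $S^V$ is the unreduced suspension of $V \setminus 0$.
    Its two cone points are the base point and $z$.
    Consider the canonical map
    \begin{equation*}
        S^V \to \Omega^\infty(\Sigma^\infty S^V \otimes \pi^* A_t),
    \end{equation*}
    and let $P$ be the space of paths in the target between the images of the two cone points.
    We obtain a map $\varphi \colon V \setminus 0 \to P$.
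    A nullhomotopy of $e_{A_t}(V)$ is a global section $\sigma$ of $P$.
    Let $F' \in \Nis_X$ be the restriction of the fiber of $\varphi$ over $\sigma$.

    Over an open subset where $V$ is trivial, the section $(1,0,\dots,0)$ of $V \setminus 0$ gives a point of $P$.
    This identifies $P$ with a loop space, and $\varphi$ with the base change of \eqref{eq:comparison}.
    The target of \eqref{eq:comparison} is connected, so $\sigma$ is Nisnevich-locally homotopic to that point.
    Hence $F'$ is Nisnevich-locally equivalent to $(\Phi_{r,t})_X$.
    By \cref{prop:fiber,lem:sections}, it has a global section.

    In particular, $V \setminus 0$ has a global section in $\Spc(X)$.
    Applying $\pi_\sharp$, we see that the projection $p \colon V \setminus 0 \to X$ has a section up to homotopy in $\Spc(k)$.
    On $V \setminus 0$ there is a tautological exact sequence of bundles
    \begin{equation*}
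        0 \to \mathcal O \to p^* V \to W \to 0.
    \end{equation*}
    Rescaling the extension class gives an $\A^1$-homotopy from $p^* V$ to $W \oplus \mathcal O$.
    So the classifying map of $p^* V$ factors through $B\mathrm{GL}_{r-1} \to B\mathrm{GL}_r$ in $\Spc(k)$.
    Composing with the section of $p$, we see that the classifying map of $V$ does too.
    Since $X$ is smooth and affine, $[X, B\mathrm{GL}_n]_{\A^1}$ is the set of isomorphism classes of bundles of rank $n$ \cite[Theorem 1]{AHW}.
    Thus $V$ splits.
\end{proof}

It remains to replace the slice truncation by a Postnikov truncation.

\begin{lem} \label{lem:postnikov}
    For $t \ge 2$, the map $A_t^V(X) \to (\tau_{\le t-2} A_t)^V(X)$ is injective.
\end{lem}
\begin{proof}
    Put $B = \tau_{\ge t-1} A_t$. We show that $B^V(X) = 0$.
    We filter the spectrum of sections of $\Sigma^\infty S^V \otimes \pi^* B$ by codimension of support.
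    The filtration is finite.
    By homotopy purity, its graded pieces are sums of the spectra $\Gamma(k(x), \Sigma^{2r-2c,r-c} B)$,
    where $x$ runs over the points of codimension $c$.
    So it suffices to show that $\pi_{2i,i}(B)(K) = 0$ for all $i \in \Z$ and all finitely generated fields $K$ over $k$.

    The group $\pi_{2i,i}(B)(K)$ is a value of the $i$-th homotopy module of $B$.
    It vanishes for $i < t-1$, and equals $\pi_{2i,i}(A_t)(K)$ for $i \ge t-1$.
    By \eqref{eq:slices}, in the second case we have to show that
    \begin{equation*}
        \pi_{2i,i}(\Sigma^{2j-u,j} H\Lambda)(K) = H^{2(j-i)-u}(K, \Lambda(j-i))
    \end{equation*}
    vanishes for each summand of $s_j \one$ with $j \le t-1 \le i$.
    If $j < i$, the weight is negative.
    If $j = i$, then $j \ge 1$ and so $u \ge 1$, and the group is $H^{-u}(K, \Lambda(0)) = 0$.
\end{proof}

\begin{thm} \label{thm:main}
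    Suppose that $r \ge 2$ and $2r \ge \delta(X)$.
    Put $t = \max(1, \delta(X) - r)$ and $s = \max(0, \delta(X) - r - 2)$.
    The following are equivalent:
    \begin{enumerate}
        \item The bundle $V$ splits.
        \item The Euler class $e_{\one}(V)$ in stable cohomotopy vanishes.
        \item The Euler class $e_{A_t}(V)$ vanishes.
        \item The Euler class $e_{\tau_{\le s}\one}(V)$ vanishes.
    \end{enumerate}
\end{thm}
\begin{proof}
    We have seen that (1) implies (2), and (2) implies (3) and (4) by naturality.
    By \cref{prop:lift}, (3) implies (1).
    Assume (4). By naturality, the Euler class in $\tau_{\le s} A_{s+2}$ vanishes.
    By \cref{lem:postnikov}, so does $e_{A_{s+2}}(V)$.
    Since $r + s + 2 \ge \delta(X)$, \cref{prop:lift} shows that $V$ splits.
\end{proof}

For $r \ge \delta(X) - 1$, condition (3) says that $c_r(V) = 0$.
So in rank at least two this recovers the theorem quoted at the start of the introduction.
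The next case is our main result.

\begin{thm} \label{thm:euler}
    Suppose that $r \ge \delta(X) - 2$. Then $V$ splits if and only if $e(V) = 0$.
\end{thm}
\begin{proof}
    If $V$ splits, then $e(V) = 0$. Conversely, suppose that $e(V) = 0$.
    If $r = 1$, then $c_1(V) = 0$, so $V$ is trivial.
    If $r \ge 2$, then $\delta(X) \le r + 2 \le 2r$.
    Hence \cref{thm:main} applies with $s = 0$, and its condition (4) says that $e(V) = 0$.
\end{proof}

\begin{cor}
    Suppose that $k$ is algebraically closed, that $X$ has dimension $d \ge 4$,
    and that the motivic cohomology group $H^{2d-3}(X, \Z/2(d-1))$ vanishes.
    Then a bundle $V$ of rank $d-2$ splits if and only if $c_{d-2}(V) = 0$.
\end{cor}
\begin{proof}
    Put $r = d-2$.
    The cofiber sequence $\Sigma^{1,1} H\Z/2 \to A_2 \to H\Z$ and the Thom isomorphism give an exact sequence
    \begin{equation*}
        H^{2r+1}(X, \Z/2(r+1)) \to A_2^V(X) \to \CH^r(X).
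    \end{equation*}
    The first group vanishes by assumption, so $c_r(V) = 0$ implies $e_{A_2}(V) = 0$.
    Now apply \cref{prop:lift}, using that $\delta(X) \le d$ by \cref{ex:artin}.
\end{proof}

\appendix

\section{Examples and Counterexamples}
\label{section:examples}
We collect the bounds on $\delta(X)$ that were used in the introduction,
and show that \cref{thm:euler} is optimal.
Let $X$ be a smooth affine variety of dimension $d$ over $k$.

\begin{exmpl} \label{ex:artin}
    We have $\delta(X) \le d + \cd(k)$.
\end{exmpl}
\begin{proof}
    The residue fields of $X$ have transcendence degree at most $d$ over $k$, so they satisfy the bound by \cite[II.4.2]{Ser}.
    By Artin's vanishing theorem \cite[XIV, Corollaire 3.2]{SGA4}, the scheme $X_{\bar k}$ has cohomological dimension at most $d$.
    The Hochschild--Serre spectral sequence gives the bound for $X$.
\end{proof}

\begin{exmpl}
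    If $k = \mathbb R$ and $X(\mathbb R) = \emptyset$, then $\delta(X) \le d$.
\end{exmpl}
\begin{proof}
    By the Artin--Lang theorem, no residue field $K$ of $X$ is formally real.
    Hence $\cd(K) = \cd(K(\sqrt{-1})) \le d$ \cite[II.4.1]{Ser}.
    The proof of \cref{lem:dimension} shows that $X$ has finite cohomological dimension $n$.
    Let $f \colon X_{\mathbb C} \to X$ be the projection.
    For a torsion sheaf $M$, the trace $f_* f^* M \to M$ is surjective,
    so $H^n_{\et}(X_{\mathbb C}, f^* M) \to H^n_{\et}(X, M)$ is surjective.
    Thus $n \le d$ by \cref{ex:artin}.
\end{proof}

For every prime $p$, Mohan Kumar \cite{MK} constructs a smooth affine complex variety of dimension $p+2$
and a unimodular row of length $p+1$ on it whose kernel is not free; see also \cite{Wen}.
The counterexamples below are immediate consequences of his.

\begin{prop} \label{prop:sharp}
    Over $\mathbb C$ there exist
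    \begin{enumerate}
        \item a bundle $V$ of rank two on a smooth affine fourfold that does not split, although $c_2(V) = 0$, and
        \item a bundle $V$ of rank two on a smooth affine fivefold that does not split, although $e(V) = 0$.
    \end{enumerate}
\end{prop}
\begin{proof}
    A bundle of rank two with trivial determinant splits only if it is trivial.
    So for (1) we can take the kernel of Mohan Kumar's row for $p = 2$, which is stably trivial.

    For (2), let $Q_7$ be the affine quadric $\sum_{i=1}^4 x_i y_i = 1$.
    The kernel of the row $(x_1,x_2,x_3,x_4)$ on $Q_7$ contains the unimodular vector $(x_2,-x_1,x_4,-x_3)$.
    It is therefore of the form $W \oplus \mathcal O$, where $W$ has rank two and trivial determinant.
    The Euler class of $W$ lies in
    \begin{equation*}
        H^2(Q_7, \KMW_2) \cong H^2(\A^4 \setminus 0, \KMW_2) = 0.
    \end{equation*}
    Mohan Kumar's row for $p = 3$ is pulled back along a map $g \colon X \to Q_7$ with $\dim X = 5$.
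    Put $V = g^* W$. Then $e(V) = 0$.
    Since $V \oplus \mathcal O_X$ is not free, $V$ is not trivial, and so it does not split.
\end{proof}

\end{document}
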